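\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hur}{H^1_{\mathrm{ur}}}
\newcommand{\pf}{\noindent Proof: }

\title{The Inverse Mordell--Weil Problem for Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

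\begin{document}
\maketitle

\begin{abstract}
Over any number field, every finite abelian group is the group of rational points of a Jacobian. Combining our construction with the recent $2$-converse theorem for elliptic curves, we show that every finitely generated abelian group is the group of rational points of a Jacobian over $\Q$. These are analogues for complete curves of the realization theorems of Claborn, Rosen and Clark.
\end{abstract}

\noindent
Terminology: $K$ is a number field with absolute Galois group $G_K$. A \textbf{curve} is smooth, projective and geometrically connected. The Jacobians of $C$ and $C'$ are $J$ and $J'$. We say $C$ has \textbf{index one} if it has a $K$-rational divisor $z$ of degree one. In that case $J(K)=\Pic^0 C$.

For a finite $G_K$-module $Z$ and $\sigma\in G_K$, put $Z_\sigma=Z/(\sigma-1)Z$. A class $y\in H^1(K,Z)$ has a well-defined value $y(\sigma)\in Z_\sigma$. A \textbf{prime with Frobenius $\sigma$} is one whose Frobenius agrees with $\sigma$ on a finite Galois extension containing all the fields under discussion. By Chebotarev's theorem there are infinitely many.

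\section{Introduction}

Claborn \cite{Claborn} proved that every abelian group is the class group of a Dedekind domain, and Leedham-Green \cite{LG} found examples quadratic over a PID. Rosen \cite{Rosen73,Rosen76} brought in Mordell--Weil groups. He realized every finitely generated abelian group by an affine elliptic curve over a suitable number field, and every countable one by an overring of an affine elliptic curve. Clark \cite{Clark} removed the countability hypothesis.

Rosen and Clark first produce a large Mordell--Weil group and then delete points of the curve, so as to kill a subgroup. Perret \cite{Perret} realizes finite abelian groups as $S$-class groups of global fields, again by deleting primes. When nothing may be deleted, a lower bound on the group is no longer enough. For number fields one meets the inverse class group problem, which is open. For curves over a fixed number field one meets the question treated here: \emph{which groups are isomorphic to $J(K)$?} By the Mordell--Weil theorem they are finitely generated.

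Mazur and Rubin \cite[Thm.~1.1]{MR} showed that for every $K$ there is an elliptic curve $E$ with $E(K)=0$. Koymans--Pagano \cite{KP} and Zywina \cite{Zy1} obtained elliptic curves of rank one over every $K$, and Zywina \cite{Zy2} reached every rank up to four. Koymans--Morgan \cite{KM} and Gajovi\'c--Park \cite{GP} obtained hyperelliptic Jacobians of every genus with ranks one and two. The latter also obtained ranks up to eleven over $\Q$. These later works prescribe small ranks, but not the torsion subgroup. We prescribe the whole group.

\begin{mainthm} \textbf{} \\
a) For every number field $K$ and every finite abelian group $T$, there is a curve $C_{/K}$ of index one with $J(K)\cong T$. More generally, $E(K)\oplus T$ occurs for every elliptic curve $E_{/K}$. \\
b) For every finitely generated abelian group $\Gamma$, there is a curve $C_{/\Q}$ of index one with $J(\Q)\cong\Gamma$. \\
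c) The conclusion of b) holds over every number field $K$ satisfying $(\ast_K)$ below.
\end{mainthm}

\begin{itemize}
\item[$(\ast_K)$] Every elliptic curve $E_{/K}$ with $E(K)[2]=0$ and $\dim\Sel_2(E)=1$ has rank one.
\end{itemize}

\noindent
By the Cassels pairing, $(\ast_K)$ follows from finiteness of the $2$-primary Shafarevich--Tate groups of elliptic curves over $K$. The statement $(\ast_\Q)$ is a case of the $2$-converse theorem in the 2026 preprint \cite[\S1]{OA}: for every elliptic curve $E_{/\Q}$, if $\dim\Sel_2(E)-\dim E(\Q)[2]$ is $0$ or $1$, then it equals the rank. This is our only use of that preprint, and part a) does not depend on it. We do not prove $(\ast_K)$ for other fields. Nor do we control the genus: part b) with genus one would say, among other things, that elliptic curves over $\Q$ have unbounded rank.

The curves are towers of cyclic covers of prime degree, built by two operations.
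\\ \\
Step I. Given $x\in J(K)$ and a prime $p$, find a cover whose Mordell--Weil group is obtained from $J(K)$ by adjoining a $p$th root of $x$, and nothing else.
\\ \\
Step II. Find a double cover whose Mordell--Weil group is $J(K)\oplus\Z$.
\\ \\
The ramification points supply the root, and a map to an elliptic curve supplies the new point. The work lies in showing that the Prym variety contributes nothing more. For this we follow Mazur and Rubin \cite{MR}, and twist at well-chosen primes to shrink a Selmer group. Two things obstruct their method here, both caused by the torsion we want to create.

First, the relevant Galois modules have constituents on which every available Frobenius acts trivially. The effect of twisting at a prime then depends on its spin \cite{FIMR}, which Chebotarev's theorem does not control. We twist at two primes of equal spin. The density argument that finds them is the doubling trick of Khare, Larsen and Ramakrishna \cite{KLR}. Symbols between pairs of primes are also central to Smith's work \cite{Smith}.

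Second, the $p$-torsion of the Prym variety contains $J[p]$, whose Galois structure becomes very complicated as the tower grows. We shrink the corresponding Selmer group by choosing Frobenius to control the subgroup generated by the branch points. This needs one cohomological property of $J[p]$, which we call admissibility, and which we show is inherited by our covers.

In $\S2$ we study the Selmer groups of a cyclic cover under twisting. The Main Theorem is proved in $\S3$.

\section{Preliminaries}

\noindent
Fix a prime $p$ and a curve $C_{/K}$ of index one and genus $g$. Put $F=K(\mu_p)$, and use a generator of $\mu_p$ to identify it with $\F_p$ over $F$. Restriction from $K$ to $F$ is injective on the cohomology of $\F_p$-modules. For local and global duality see \cite[Ch.~I]{Milne}.

\subsection{Admissible curves} \textbf{} \\ \\
\noindent
Let $\kappa$ denote the Kummer map for multiplication by $p$. A class in $H^1(K,J[p])$ is \textbf{Kummer at $v$} if its localization lies in $\kappa(J(K_v))$.

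For $x\in J(K)$, the pair $(C,x)$ is \textbf{$p$-admissible} if there is a finite set of places $\Sigma$ with the following property. If $y\in H^1(K,J[p])$ is Kummer at every $v\in\Sigma$, and
\[ y(\sigma)\in\F_p\,\kappa(x)(\sigma)\quad\text{for all }\sigma\in G_F, \]
then $y\in\F_p\,\kappa(x)$. The set $\Sigma$ may always be enlarged. We call $C$ $p$-admissible if $(C,0)$ is.

\begin{lemma}\label{ell}
An elliptic curve $E$ is $p$-admissible for every $p$.
\end{lemma}
\pf If $y(\sigma)=0$ for all $\sigma\in G_F$, then $y|_F$ is inflated from a subgroup of $\mathrm{SL}_2(\F_p)$. It vanishes on a Sylow $p$-subgroup, because that group is cyclic. Hence $y=0$. \qed

\subsection{Cyclic covers} \textbf{} \\ \\
\noindent
Let $\pi:C'\ra C$ be a ramified Galois cover over $K$, with group generated by an automorphism $\gamma$ of order $p$. Over $\overline K$ it has an equation $Y^p=f$. Let $B\subset C(\overline K)$ be the branch locus and $m_b\in\F_p^\times$ the order of $f$ at $b\in B$. For a divisor $D$ supported on $B$, let $\widetilde D$ be the divisor on $C'$ with $p\widetilde D=\pi^*D$.

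Since $\pi$ has no \'etale subcover, $\pi^*:J\ra J'$ is injective and $A=\ker(\Nm:J'\ra J)$ is connected. The dual of $A$ is $A'=J'/\pi^*J$. Put $\lambda=\gamma-1$. Let $\psi:A\ra A'$ be the projection, and let $\psi':A'\ra A$ be induced by $\lambda$. Both composites equal $\lambda$. Set
\[ V=\ker\psi=\pi^*J[p],\qquad N=\ker\psi'=J'^{\gamma}/\pi^*J,\qquad M=A[\lambda]=J'^\gamma[p]. \]
We identify $V$ with $J[p]$. Every $\gamma$-invariant divisor class over $\overline K$ contains an invariant divisor. The invariant principal divisors are generated by pullbacks and $\operatorname{div}Y$. So, as in \cite{PS},
\[ N=\Big\{\sum n_b\,b\in\F_p[B]:\sum n_b=0\Big\}\Big/\Big\langle\sum m_b\,b\Big\rangle. \]
In the exact sequence $0\ra V\ra M\ra N\ra0$, the class of $D$ lifts to $\widetilde D-\pi^*P$, where $pP$ is linearly equivalent to $D$. Let $\delta_\sigma:N^\sigma\ra V_\sigma$ be the connecting map. For a $\sigma$-invariant divisor $D$ we get
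\begin{equation}\label{delta}
\delta_\sigma(D)=-\kappa(D-(\deg D)z)(\sigma).
\end{equation}

For $Z=V$ or $N$, let $W_v(Z)\subset H^1(K_v,Z)$ be the local condition for descent by $\psi$ or $\psi'$ respectively. Let $S_Z\subset H^1(K,Z)$ be the Selmer group. The isogeny $\psi$ is a polarization, and the dual of $\psi'$ is $-\gamma^{-1}\psi'$. Hence $Z$ carries a perfect equivariant pairing $(\ ,\ )$ into $\mu_p$, symmetric or skew-symmetric, and \emph{$W_v(Z)$ is its own orthogonal complement}. At a good prime $v\nmid p$ it is the unramified subgroup $\Hur=Z_{\mathrm{Frob}_v}$. The ratio $\#\mathrm{coker}/\#\ker$ on rational points is multiplicative in $\lambda=\psi'\psi$, so
\begin{equation}\label{rank}
\frac{\rank A(K)}{p-1}\le\dim S_V+\dim S_N-\dim V^{G_K}-\dim N^{G_K}.
\end{equation}

The \textbf{twist} of $C'$ by $\chi\in H^1(K,\F_p)$ is the cover on which $\sigma$ acts as $\gamma^{\chi(\sigma)}\sigma$. Twisting changes neither $V$, $M$, $N$ nor the pairings. It changes only the local conditions.

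If $\sigma$ acts trivially on $A[\lambda]$ and $A'[\lambda]$, define $\phi_\sigma$ on $V$ and on $N$ by
\[ \phi_\sigma(n)=(\sigma-1)\lambda^{-1}n. \]
The division takes place in $A$ for $V$ and in $A'$ for $N$. This endomorphism is additive in $\sigma$, and $\phi_\gamma=1$.

\subsection{Local conditions} \textbf{} \\ \\
\noindent
Let $v\nmid p$ be a prime of good reduction for $J'$ with Frobenius $\sigma\in G_F$, and let $\chi$ be ramified at $v$. Choose an inertia element $\tau$ with $\chi(\tau)=1$ and a Frobenius element $\sigma_v$ with $\chi(\sigma_v)=0$. The \textbf{residue} of a local class is its value at $\tau$. Let $u$ be the unramified character with $u(\sigma_v)=1$.

\begin{lemma}\label{local}
The local conditions of the twist by $\chi$ satisfy the following. \\
a) $W_v(V)\cap\Hur=\im\delta_\sigma$. In particular, $W_v(V)=\Hur$ if $\delta_\sigma$ is onto. \\
b) The residues of $W_v(N)$ form $\ker\delta_\sigma$, and $W_v(N)\cap\Hur=(\ker\delta_\sigma)^\perp$. \\
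c) If $\sigma$ is trivial on $A[\lambda]$, $A'[\lambda]$ and $\mu_{4p}$, then
\[ W_v(Z)=\{n\chi+\phi_\sigma(n)u: n\in Z\}, \]
and $\phi_\sigma$ is self-adjoint. Here $\phi_\sigma$ is computed before twisting.
\end{lemma}
\pf As $v\nmid p$, the local conditions come from $p$-power torsion points. On these, $\tau$ acts as $\gamma$ after twisting. So $W_v(N)$ consists of the cocycles
\begin{equation}\label{cocycle}
\tau\mapsto\psi(m),\qquad\sigma_v\mapsto(\sigma-1)\widetilde m\qquad(m\in M^\sigma,\ \psi'\widetilde m=m).
\end{equation}
The same holds for $W_v(V)$, with the roles of $A$ and $A'$ exchanged. Such a cocycle for $V$ is unramified exactly when the point of $A'[\lambda]^\sigma$ lies in $N$, which gives a). Since $\psi(M^\sigma)=\ker\delta_\sigma$, self-duality gives b). The formula in c) is immediate. Self-adjointness is the isotropy of $W_v(Z)$, because $\chi\cup\chi=u\cup u=0$. \qed

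\begin{lemma}\label{norm}
Let $v$ be a place at which $\Nm:J'(K_v)\ra J(K_v)$ is onto. Then $W_v(V)=\kappa(J(K_v))$. Moreover, if $y\in H^1(K,V)$ and $\pi^*y\in H^1(K,J'[p])$ is Kummer at $v$, then so is $y$.
\end{lemma}
\pf The $\psi$-descent class of the image of $P\in J'(K_v)$ in $A'$ is $-\kappa(\Nm P)$. So $W_v(V)$ contains the Kummer image, and both have half the dimension of $H^1(K_v,V)$. By local duality, surjectivity of the norm also makes $H^1(K_v,J)\ra H^1(K_v,J')$ injective. \qed
\\ \\
Suppose $p=2$ and $\#B>4$. Call an odd prime $w$ \textbf{nodal} if $C$ has good reduction there, $C'$ has semistable reduction with one node, and some inertia element $t$ acts on $B$ as a transposition. This property is preserved by twists unramified at $w$.

\begin{lemma}\label{nodal}
At a nodal prime, $W_w(Z)=\Hur$ for $Z=V,N$. Moreover $N\cap(t-1)A'[2^\infty]=(t-1)N$.
\end{lemma}
\pf Inertia acts on the $2$-adic Tate modules of $A$ and $A'$ by powers of one transvection. This is nontrivial modulo $2$, since $N$ is a subquotient of both $A[2]$ and $A'[2]$. So the inertia invariants of $A[2^\infty]$ and $A'[2^\infty]$ are divisible. Frobenius has finitely many fixed points on them, so their unramified cohomology vanishes. Hence $\Hur\subset W_w(Z)$, and equality follows from self-duality. Finally, $(t-1)A'[2^\infty]\cong\Q_2/\Z_2$ has just one element of order two. \qed

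\subsection{Twisting at one or two primes} \textbf{} \\ \\
\noindent
From now on $S$ is a finite set of places. It contains the infinite places, those above $p$, the bad primes of the current cover, and every prime previously singled out.

\begin{lemma}\label{chars}
a) Suppose $\sigma,\sigma'\in G_F$ agree modulo $[G_F,G_F]$. Let $v\ne v'$ be primes outside $S$ with these Frobenius elements. Then some $\chi$ is ramified exactly at $v,v'$ and trivial at every place of $S$. \\
b) Let $p=2$, let $t$ lie in the inertia group of an odd prime $w\in S$, and let $v\notin S$ have Frobenius $\sigma\in t[G_K,G_K]$. Then some $\chi$ is ramified exactly at $v$ and trivial at every place of $S\setminus\{w\}$.
\end{lemma}
\pf Use a ray class group with large modulus supported on $S$. In a), the quotient of suitable primes of $F$ over $v,v'$ has a generator which is a local $p$th power above $S$. Corestrict its Kummer character to $K$. In b), $v$ has a generator which is a unit at $w$ and a square at the rest of $S$. \qed

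\begin{lemma}\label{drop}
Change the local conditions for $Z$ at one good prime $v$ only, from $\Hur$ to a self-dual $W$ meeting $\Hur$ in a hyperplane. If some $y\in S_Z$ has $y_v\notin W$, then the new Selmer group is a proper subspace of $S_Z$.
\end{lemma}
\pf A new Selmer class is orthogonal at $v$ to $W\cap\Hur$. By global reciprocity it is also orthogonal to $y_v$. So it is unramified at $v$, and lies in $S_Z$. \qed

\subsection{Twin primes} \textbf{} \\ \\
\noindent
Let $L$ be the field cut out by $A[\lambda]$, $A'[\lambda]$, $B$ and $\mu_{4p}$. It does not change under twisting. Put $G=\Gal(L/K)$.

\begin{lemma}\label{twins}
Let $\sigma\in G_L$, and let $h_0\in G$ fix $\mu_p$. There are primes $\qq,\qq'$ of $L$ with Frobenius $\sigma$, over distinct completely split primes $v,v'\notin S$, and a character $\theta\in H^1(L,\F_p)$, with the following properties. The character $\theta$ is trivial above $S$ and ramified exactly at $\qq,\qq'$. If $\chi=\cores_{L/K}\theta$ and $\Theta(n)=\cores_{L/K}(n\theta)$ for $n\in Z$, then
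\[ \Theta(n)_v=n\chi+(h_0^{-1}-1)n\,u,\qquad\Theta(n)_{v'}=n\chi-(h_0-1)n\,u. \]
The local invariants of $\chi\cup u$ at $v$ and $v'$ are opposite and nonzero.
\end{lemma}
\pf Enlarge $S$ so that the $S$-integers of $L$ form a PID. Write $[a/\qq]\in\F_p$ for the $p$th power residue symbol. For each completely split $\qq$ with Frobenius $\sigma$, choose a generator $\alpha$. The \emph{type} of $\qq$ consists of the classes of $\alpha$ modulo local $p$th powers above $S$, together with the symbols $[h\alpha/\qq]$ for $h\in G$, $h\ne1$. There are finitely many types, so the primes of some type form a set $X$ of positive upper density.

For $\qq,\qq'\in X$ with generators $\alpha,\alpha'$, put $a=\alpha/\alpha'$. We claim that we can arrange
\begin{equation}\label{symbols}
[ha/\qq']=\begin{cases}-1&h=h_0,\\ 0&h\ne h_0,\end{cases}\qquad\text{for all }h\ne1.
\end{equation}
The type fixes $[h\alpha'/\qq']$. So for fixed $\qq$, (\ref{symbols}) is a Chebotarev condition on $\qq'$ of density $p^{1-\#G}$. The conditions attached to primes $\qq$ over distinct primes of $K$ are independent, as their fields ramify at different primes outside $S$. The union of sufficiently many of these sets has density as close to $1$ as we please. It therefore contains infinitely many primes of $X$, which proves the claim.

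Apply Hilbert reciprocity to $(h\alpha,\alpha')$ and to $(h\alpha,\alpha)$. The terms above $S$ agree, so
\[ [h\alpha/\qq']-[\alpha'/h\qq]=[h\alpha/\qq]-[\alpha/h\qq]. \]
Since $[h\alpha/\qq]=[h\alpha'/\qq']$, this says $[a/h\qq]=-[ha/\qq']$.

Let $\theta$ be the Kummer character of $a$. We have shown that, for $h\neq 1$, the conjugate ${}^h\theta$ vanishes at the Frobenius elements of $\qq$ and $\qq'$ with two exceptions. It takes the value $1$ at $\qq$ if $h=h_0^{-1}$, and the value $-1$ at $\qq'$ if $h=h_0$. Now use
\[ \Theta(n)|_{G_L}=n\chi+\sum_{h\ne1}(h-1)n\cdot{}^h\theta. \]
The last assertion holds because $a$ has valuations $1$ and $-1$ at $\qq$ and $\qq'$. \qed

\begin{prop}\label{twintwist}
Suppose that $\phi=\phi_\sigma$ is invertible on $V$ and on $N$, and that $h_0$ acts trivially on $V$. Twist by the character $\chi$ of Lemma \ref{twins}. \\
a) The dimension of $S_V$ does not change. \\
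b) If $h_0=1$, then $y\mapsto y+\Theta(\phi^{-1}y(\sigma))$ is an isomorphism from the old $S_N$ to the new one. \\
c) Suppose $h_0$ acts on $B$ as a transposition if $p$ is odd, and as a $3$-cycle if $p=2$. If $y\mapsto\phi^{-1}y(\sigma)$ maps $S_N$ onto $N/N^{h_0}$, then $\dim S_N$ drops by at least $\dim N/N^{h_0}$.
\end{prop}
\pf Let $y'$ be a new Selmer class for $Z$, with residues $n$ at $v$ and $n'$ at $v'$. By Lemma \ref{local}c), its localizations are $n\chi+\phi(n)u$ and $n'\chi+\phi(n')u$. Pair it with every $\Theta(m)$, and with every old Selmer class $y$. Global reciprocity gives
\begin{equation}\label{recip}
\phi(n-n')=(h_0-1)n+(h_0^{-1}-1)n',\qquad(n-n',\,y(\sigma))=0.
\end{equation}
If $h_0$ is trivial on $Z$, then $n=n'$. So $y=y'-\Theta(n)$ is an old Selmer class with $y(\sigma)=\phi(n)$. Conversely, every old class gives a new one in this way. This proves a) and b).

In c), the vector $\phi(n-n')$ lies in $(h_0-1)N$, whose orthogonal complement is $N^{h_0}$. As $\phi$ is self-adjoint, it is also orthogonal to every $\phi^{-1}y(\sigma)$. So it is zero, and $n=n'$. Then (\ref{recip}) gives $(h_0+h_0^{-1}-2)n=0$, which in both cases forces $n\in N^{h_0}$. So $y=y'-\Theta(n)$ is an old class with $\phi^{-1}y(\sigma)=n\in N^{h_0}$, and it determines $y'$. \qed

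\section{Proof of the Main Theorem}

\noindent
Here are the precise forms of Steps I and II. In both, $C$ has index one.

\begin{thm}\label{root}
Let $x\in J(K)$, and suppose that $C$ and $(C,x)$ are $p$-admissible. There are a cyclic cover $\pi:C'\ra C$ of degree $p$, with $C'$ of index one, and a point $x'\in J'(K)$, such that: \\
a) $\pi^*$ is injective, $J'(K)/\pi^*J(K)$ has order $p$ and is generated by $x'$, and $px'=[F:K]\,\pi^*x$. \\
b) $(C',x')$ is $p$-admissible, and $C'$ is $\ell$-admissible for every prime $\ell$ for which $C$ is.
\end{thm}

\begin{thm}\label{point}
Assume $(\ast_K)$. Suppose that $C$ is $2$-admissible and $g\ge1$. There is a $2$-admissible double cover $C'$ of index one with $J'(K)\cong J(K)\oplus\Z$.
\end{thm}

\noindent
These imply the Main Theorem. Start from an elliptic curve $E$, which is admissible at all primes by Lemma \ref{ell}. To add a summand $\Z/p^k\Z$, apply Theorem \ref{root} $k$ times: first with $x=0$, and afterwards with the point $x'$ just constructed. Indeed, suppose $J(K)=\Gamma_0\oplus\langle x\rangle$ with $x$ of order $p^j$. Then $J'(K)=\pi^*\Gamma_0\oplus\langle x'\rangle$ with $x'$ of order $p^{j+1}$. In this way we obtain $E(K)\oplus T$. Taking $E(K)=0$ \cite[Thm.~1.1]{MR} completes part a). Repeated use of Theorem \ref{point} then gives c), and hence b).

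We prove the two theorems together.

\subsection{Three families of covers} \textbf{} \\ \\
\noindent
Fix a set $\Sigma$ witnessing the $p$-admissibility hypotheses. Let $d$ be a large integer prime to $p$, and put $\LL_0=\mathcal O(dz)$ and $\LL_1=\mathcal O(dz+x)$. We use covers $Y^p=f$ of the following types.
\\ \\
\emph{Type I} (Theorem \ref{root}, $F\ne K$). Take $f_i\in H^0(C_F,\LL_i)$ for $i=0,1$. Divide $f_0f_1$ by a fixed $K$-rational meromorphic section of $\LL_0\otimes\LL_1$, and corestrict the resulting Kummer character from $F(C)$ to $K(C)$. This defines a $\Z/p\Z$-cover over $K$. Over $F$ it is given by
\[ f=\prod_{h\in\Gal(F/K)}(hf_0)^{m_h}(hf_1)^{m_h}, \]
where $0<m_h<p$ and $h^{-1}$ acts on $\mu_p$ by $m_h$. Note that $p\mid\sum m_h$.
\\ \\
\emph{Type II} (Theorem \ref{root}, $F=K$). Take $f=f_0f_1f_2$, where $f_0,f_1$ are as before and $f_2\in H^0(C,(\LL_0\otimes\LL_1)^{p-1})$.
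\\ \\
\emph{Type III} (Theorem \ref{point}; $p=2$ and $x=0$). Choose an odd prime $w_E$ of good reduction for $C$, and add it to $\Sigma$. By weak approximation, choose an irreducible cubic $R(X)=\prod_{j}(X-e_j)$ such that $E:Y^2=R(X)$ has multiplicative reduction at $w_E$, with discriminant of odd valuation. Inertia at $w_E$ transposes two of the $e_j$ and is trivial on $V$. So $G_{K(V)}$ permutes the $e_j$ through the full symmetric group. Take
\[ f=c\,f_0\prod_{j=1}^3(f_1-e_jf_0),\qquad f_0,f_1\in H^0(C,\LL_0),\ c\in K^\times. \]

In each type we call the zero divisors of the displayed factors \textbf{blocks}. Write $B_i$ for the block of $f_i$ when this is one of the factors. The parameters for which $f\neq0$ and the blocks are reduced and disjoint form an open subset $\U$ of an affine space over $K$. Over $\overline K$, the factors in types I and II vary independently. The complement of $\U$ consists of the hypersurfaces where a block has a double point, those where blocks meet, and in type III the hyperplane $c=0$. At a general point of a hypersurface of the first two kinds, all collisions occur at a single point of $C$.

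Let $x_i$ be the sum of the $K$-conjugates of $B_i$. The divisors $\widetilde x_0$ and $\pi^*z$ have coprime degrees, so $C'$ has index one. In types I and II, put $x'=\widetilde x_1-\widetilde x_0$, with image $n_0\neq 0$ in $N$. Then $px'=[F:K]\pi^*x$. In type III, put $x'=0$.

The block $B_0$ is $G_F$-stable and has $d$ points. This has a useful consequence:
\begin{itemize}
\item[(P)] The map $\F_p[\{(a,b)\in B^2:a\ne b\}]\ra N$, $(a,b)\mapsto a-b$, has a $G_F$-equivariant section.
\end{itemize}
To see this, represent $n\in N$ by the vector whose coordinates on $B_0$ sum to zero. Send it to $d^{-1}\sum n_a\,(a,b)$, summed over $a\in B$ and $b\in B_0\setminus\{a\}$.

\subsection{Monodromy} \textbf{} \\ \\
\noindent
Let $\widehat B=\{(b,P):b\in B,\ P\in J(\overline K),\ pP=b-z\}$. Let $\G$ be the finite group through which $\pi_1(\U)$ acts on $J'[p^2]$, on $\mu_{4p}$, on $\widehat B$, and on the $p$th roots of $x$ and of $x'$. Let $\G^0$ be the image of the geometric fundamental group, and write $\G/\G^0=\Gal(K_0/K)$. The field $K_0$ contains $F$, the points of $V$, the $p$th roots of $x$, and in type III the $e_j$. The automorphism $\gamma$ defines a central element of $\G$. It lies in $\G^0$, being the monodromy of the loop that rescales $f_0$ (or $c$, in type III).

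\begin{lemma}\label{mono}
a) The group $\G^0$ induces every permutation of $B$ preserving the blocks. Its commutator subgroup induces those which are even on each block. It also induces every translation $(b,P)\mapsto(b,P+\xi_b)$ of $\widehat B$ for which the $\xi_b\in V$ sum to zero on each block. \\
b) In types I and II, let $a,b$ lie in different blocks. Some $t\in\G^0$ acts trivially on $A[\lambda]$, $A'[\lambda]$ and $B$, has $\phi_t=0$ on $V$, and satisfies
\[ \phi_t(n)=k\Big(\frac{n_a}{m_a}-\frac{n_b}{m_b}\Big)(b-a)\quad\text{on }N,\qquad k\in\F_p^\times. \]
\end{lemma}
\pf a) Fix a block. By Riemann--Roch, the space of parameters with two marked points in this block is open in a vector bundle over the complement of the diagonal in $C^2$. It stays irreducible when we also mark lifts of the points to $\widehat B$, because the pullback of $[p]:J\ra J$ to $C$ is connected. So $\G^0$ is transitive on pairs of points of $\widehat B$ lying over distinct points of the block.

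The local monodromy at a double point exchanges two fibres of $\widehat B\ra B$, compatibly with $V$, and fixes everything else. Hence all such involutions within the block occur, and they are conjugate. The product of two of them is a commutator. These products generate the stated permutations and translations.

b) Work over $\C$, and let $t$ be the monodromy of a collision of $a$ with $b$. It lifts the full twist on a disc containing $a$ and $b$. Let $\varpi$ be the $\gamma$-equivariant projection from $H_1(C',\widetilde B;\Q)$ onto $H_1(A,\Q)$, and put
\[ \Lambda=H_1(A,\Z)\ \subset\ \Lambda'=\varpi H_1(C',\Z)\ \subset\ \Lambda''=\varpi H_1(C',\widetilde B;\Z). \]
By Abel--Jacobi, $\Lambda'/\Lambda=V$ and $\Lambda''/\Lambda'=N$, the latter via the boundary map. Thus $\Lambda''=\lambda^{-1}\Lambda$.

Cut $C$ into a single cell by a graph with vertex set $B$. Choose the graph so that one edge $\alpha$ joins $a$ to $b$ inside the disc, one edge $\beta$ joins $a$ to an outside vertex, and the other edges avoid the disc. Lifts of the edges generate $\Lambda''$ over $\Z[\gamma]$. The twist $t$ fixes the outside edges and multiplies $\alpha$ by a power of $\gamma$. It adds $\pm\gamma^i(1-\gamma^j)\alpha$ to $\beta$, where $p\nmid j$.

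So $\phi=(t-1)/\lambda$ maps $\Lambda''$ into $\Z[\gamma]\alpha$. Therefore $t$ is trivial on $A[\lambda]$, and on its Cartier dual $A'[\lambda]$. It follows that
\[ \phi\Lambda'\subset\Lambda'\cap\Z[\gamma]\alpha=\lambda\Z[\gamma]\alpha\subset\Lambda, \]
so $\phi_t=0$ on $V$. On $N$, the map $\phi_t$ is $b-a$ times a linear form in $n_a,n_b$, which is nonzero on $\beta$. This form kills $\sum m_b\,b$, which determines it up to a scalar. \qed

\subsection{Choosing the cover} \textbf{} \\ \\
\noindent
We choose a point of $\U(K)$ with the following properties.
\begin{enumerate}
\item[(i)] For $v\in\Sigma$, the closed points of $B$ generate $\Pic(C_{K_v})/p$. In type III, $c$ is a unit at $w_E$.
\item[(ii)] If $p=2$, there is a nodal prime $w\notin\Sigma$. Its transposition lies in $B_2$ in type II, and in $B_0$ in type III. In type III, $Y^2=cR(X)$ has good reduction at $w$.
\item[(iii)] The specialization $\rho:G_K\ra\G$ is onto.
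\end{enumerate}
For (i), let $F_v$ be a completion of $F$ above $v$. Finitely many closed points generate $\Pic(C_{F_v})/p$, and for large $d$ we may require $B_0$ to contain them. Their images generate $\Pic(C_{K_v})/p$, since $p\nmid[F_v:K_v]$. For (ii), take a general point of the appropriate double point hypersurface over a number field, and a large prime $w$ split in that field. Then take a congruent $K_w$-point at which the equation of the hypersurface has valuation one. Conditions (i) and (ii) thus hold on nonempty open sets of local points. Hilbert irreducibility with weak approximation \cite[Ch.~3]{Serre} gives all three.

Branch points and $p$th multiples are norms. So by (i), \emph{Lemma \ref{norm} applies at every $v\in\Sigma$, for every twist.}

Let $K_1$ be the fixed field of $\ker\rho$. Choose a finite set $\Sigma_1$ of large good primes, of at least two residue characteristics, whose Frobenius elements represent all conjugacy classes in $\rho(G_F)$. From now on, \emph{the cover is the twist of the chosen one by a character $\chi$ which is ramified at every prime of $\Sigma_1$ and unramified at $w$ and $w_E$.} Such characters exist by the Grunwald--Wang theorem. Every later twist will preserve these conditions.

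Galois now acts through $\rho_\chi=\gamma^\chi\rho$. Inertia at $\Sigma_1$ maps onto $\langle\gamma\rangle$, so $\rho_\chi$ is again onto $\G$. Let $K_\chi$ be the compositum of $K_1$ with the field of $\chi$. Lemma \ref{mono}a) shows that $N^{G_F}$ consists of vectors constant on blocks. One reads off that
\[ N^{G_K}=\F_pn_0\ \text{ in types I and II},\qquad N^{G_K}=0\ \text{ in type III}. \]

\begin{lemma}\label{torsion}
If $P\in J'(K)$ and $\lambda P$ is torsion, then $\gamma P=P$.
\end{lemma}
\pf At $v\in\Sigma_1$ we have $\gamma\tau P=P$, where $\tau$ is an inertia element acting on the untwisted Jacobian. That Jacobian has good reduction, so $\lambda P$ reduces to zero. This happens in two residue characteristics, so $\lambda P=0$. \qed

\begin{lemma}\label{inflated}
The classes of $S_N$ that vanish on $G_{K_1}$ form a space of dimension at most $\dim V^{G_K}$.
\end{lemma}
\pf Such a class $y$ is unramified at $\Sigma_1$. By Lemma \ref{local}b), $y(\sigma)$ is orthogonal to $\ker\delta_\sigma$ for every $\sigma\in G_F$.

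For $a\ne b$ in $B$, let $H_{ab}\subset G_F$ be the subgroup fixing both points. On it we have the character $\eta_{ab}=(a-b,y)$ and a cocycle $\kappa_{ab}$ representing $\kappa(a-b)$. By (\ref{delta}), $\eta_{ab}(\sigma)=0$ whenever $\kappa_{ab}(\sigma)=0$.

Let $\mathcal T\subset G_F$ be the subgroup acting trivially on $B$ and $V$. By Lemma \ref{mono}a), $\kappa_{ab}$ maps $\mathcal T$ onto $V$. So on $\mathcal T$, the character $\eta_{ab}$ is the Weil pairing of $\kappa_{ab}$ with a unique $\beta_{ab}\in V$. For distinct $a,b,b'$, the pair $(\kappa_{ab},\kappa_{bb'})$ maps $\mathcal T$ onto $V^2$. Also $\eta_{ab}+\eta_{bb'}=\eta_{ab'}$, and likewise for $\kappa$. Hence all the $\beta_{ab}$ equal a single $\beta$, which is $G_K$-invariant because $y|_{\mathcal T}$ is equivariant.

Suppose $\beta=0$. Any element of $H_{ab}$ can be multiplied by one of $\mathcal T$ so as to make $\kappa_{ab}$ vanish. So every $\eta_{ab}$ is zero on all of $H_{ab}$. By the dual of (P) and Shapiro's lemma, $y=0$. Thus $y\mapsto\beta$ is a linear injection into $V^{G_K}$. \qed

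\subsection{The Selmer group $S_V$} \textbf{} \\ \\
\noindent
To \textbf{steer} $\sigma\in G_F$ is to multiply it on the left by an element of $[G_{K_0},G_{K_0}]$. This does not change $\sigma$ on $K_0$ or modulo $[G_F,G_F]$. Nor does it change $y(\sigma)$, for any class $y$ whose coefficient module is trivial over $K_0$.

By Lemma \ref{mono}a), steering can alter the action of $\sigma$ on $B$ by any permutation that is even on each block. After that, it can give arbitrary values to the elements
\[ k_\sigma(O)=\kappa(O-(\#O)z)(\sigma)\in V_\sigma, \]
where $O$ runs over the orbits of $\sigma$ on $B$, subject to one constraint. The sum over the orbits in each $\sigma$-stable union of blocks is fixed, and it is a multiple of $\kappa(x)(\sigma)$.

In particular, \emph{if a subspace $V_1\subset V_\sigma$ contains $\kappa(x)(\sigma)$, we can steer $\sigma$ so that $\im\delta_\sigma=V_1$.} Arrange that $\sigma$ has at least $2g+2$ fixed points in $B_0$. Then every class in $N^\sigma$ has an invariant representative. Put all the values $k_\sigma(O)$ in $V_1$, with one fixed point having value $0$ and the values of $2g$ others spanning $V_1$. Now apply (\ref{delta}).

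\begin{prop}\label{SV}
Some twist has $S_V\subset\F_p\kappa(x)$.
\end{prop}
\pf Let $y\in S_V\setminus\F_p\kappa(x)$. By Lemma \ref{norm}, $y$ is Kummer at $\Sigma$. By admissibility, there are $\sigma\in G_F$ and a hyperplane $V_1\subset V_\sigma$ containing $\kappa(x)(\sigma)$ but not $y(\sigma)$. Steer $\sigma$ in two ways, to get $\sigma_1$ with $\im\delta_{\sigma_1}=V_1$ and $\sigma_2$ with $\delta_{\sigma_2}$ onto. Twist by the character of Lemma \ref{chars}a). By Lemmas \ref{local}a) and \ref{drop}, $S_V$ shrinks. Repeat. \qed

\subsection{The Selmer group $S_N$ in types I and II} \textbf{} \\ \\
\noindent
Put $i(x)=\dim\F_p\kappa(x)$ and $\nu=\dim V^{G_K}+1-i(x)$. We seek a twist with
\begin{equation}\label{goal}
\dim S_V\le i(x),\qquad\dim S_N\le\nu.
\end{equation}

\begin{lemma}\label{Kchi}
The classes of $S_N$ that vanish on $G_{K_\chi}$ form a space of dimension at most $\nu$.
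\end{lemma}
\pf On $G_{K_1}$ such a class equals $n\chi$, with $n\in N^{G_K}=\F_pn_0$. If $i(x)=0$, we are done by Lemma \ref{inflated}. Otherwise, since $C$ is admissible, some $v\in\Sigma_1$ has Frobenius $\sigma$ with $\kappa(x)(\sigma)\ne0$. So $\delta_\sigma(n_0)\ne0$. But $n$ is the residue at $v$, and lies in $\ker\delta_\sigma$ by Lemma \ref{local}b). Hence $n=0$, and Lemma \ref{inflated} applies again. \qed

\begin{prop}\label{reduce}
Let $r=1$ if $p$ is odd, and $r=2$ if $p=2$. If $\dim S_N\ge\nu+r$, then a further twist lowers $\dim S_N$ by at least $r$ and preserves $\dim S_V$.
\end{prop}
\pf Let $U$ be the space of $\F_p$-valued functions on the points of $x_0$, modulo those constant on each block. Restriction gives a surjection $\pr:N\ra U$. Over $F$, the module $U$ is a sum of pairwise nonisomorphic, absolutely irreducible modules, one for each block, because $p\nmid d$. As $G_K$ permutes these transitively, $U$ is absolutely irreducible, and it is nontrivial. Let
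\[ S^\flat=\{y\in S_N:\pr y\text{ vanishes on }G_{K_1}\}. \]

We first arrange that $\dim S^\flat\le\nu$. If this fails, Lemma \ref{Kchi} gives $y\in S^\flat$ and $\sigma_0\in G_{K_\chi}$ with $n=y(\sigma_0)\ne0$. Here $\pr n=0$. Choose $a\in B_0$ and $b\in B$ with $n_a/m_a\ne n_b/m_b$. These points lie in different blocks. Let $t$ be as in Lemma \ref{mono}b).

Choose $j\in\F_p^\times$ so that $\phi=j+\phi_t$ is invertible on $N$. This is possible because $\phi_t$ has rank one, and is nilpotent if $p=2$. On $V$ we have $\phi=j$. The vector $\phi^{-1}n$ is $j^{-1}n$ plus a nonzero multiple of $b-a$, so $\pr\phi^{-1}n\ne0$. Choose $\sigma\in G_L$ with $\rho_\chi(\sigma)=\gamma^jt$, so that $\phi_\sigma=\phi$. Replacing $\sigma$ by $\sigma\sigma_0$ if necessary, we have $\pr\phi^{-1}y(\sigma)\ne0$.

Now twist as in Proposition \ref{twintwist}b). Suppose $y_1+\Theta(n_1)$, with $n_1=\phi^{-1}y_1(\sigma)$, lies in the new $S^\flat$. Its residue at $v$ is $n_1$, so $\pr n_1=0$. Then $\pr\Theta(n_1)=0$, and $y_1$ lies in the old $S^\flat$. The class $y_1=y$ is excluded, so $\dim S^\flat$ has dropped. Both Selmer dimensions are unchanged. After finitely many steps, $\dim S^\flat\le\nu$.

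Choose $y_1,\dots,y_r\in S_N$ independent modulo $S^\flat$. By absolute irreducibility, $(\pr y_1,\dots,\pr y_r)$ maps $G_{K_1}$ onto $U^r$. It still maps $G_{K_\chi}$ onto $U^r$, since $U^r$ has no nonzero trivial quotient. Take $h_0$ from $\G^0$, acting on $B$ as a transposition ($r=1$) or a $3$-cycle ($r=2$) in $B_0$. Then $N/N^{h_0}$ is an $r$-dimensional quotient of $U$. Choose $\sigma$ with $\rho_\chi(\sigma)=\gamma$, so that $\phi_\sigma=1$. Multiply it by an element of $G_{K_\chi}$ so that the $y_i(\sigma)$ span $N/N^{h_0}$. Proposition \ref{twintwist} finishes the proof. \qed
\\ \\
For $p=2$ we must also be able to change the parity.

\begin{prop}\label{parity}
If $p=2$, a further twist raises $\dim S_N$ by exactly one and preserves $S_V$.
\end{prop}
\pf We are in type II, with blocks of sizes $d,d,2d$ and $d$ odd. Let $H\subset G_K$ be the subgroup fixing all $P$ with $2P=x$. It acts trivially on $V$, and contains both $G_{K_0}$ and the inertia element $t$ at $w$. Steer $t$ to an element $\sigma$ which is a single cycle on $B_1$, a single cycle on $B_2$, and has $2g$ fixed points and one further cycle on $B_0$. The signs permit this. Arrange also that the values $k_\sigma$ at the $2g$ fixed points form a basis of $V$.

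Since $\sigma$ has an orbit of odd length, every class in $N^\sigma$ has an invariant representative. So $\dim N^\sigma=2g+1$. As $\kappa(x)(\sigma)=0$, the map $\delta_\sigma$ is onto, with kernel $\F_2n_0$. Twist by the character $\chi'$ of Lemma \ref{chars}b). By Lemmas \ref{local} and \ref{nodal}, $S_V$ is unchanged, and the conditions for $N$ change only at $v$.

We claim that $n_0\chi'$ is a new Selmer class. It is unramified at $w$, so only $v$ needs checking. The point $m=x'-\pi^*P\in M$ lifts $n_0$ and is fixed by $H$. Choose $\widetilde m$ with $\psi'\widetilde m=m$. Then $h\mapsto(n_0,(h-1)\widetilde m)$ is a character of $H$. It vanishes at $t$, because $(t-1)\widetilde m\in(t-1)N$ by Lemma \ref{nodal}. Hence it vanishes at $\sigma\in t[H,H]$. So the cocycle (\ref{cocycle}) differs from $n_0\chi'$ by an unramified class in $n_0^\perp$. The claim follows from Lemma \ref{local}b).

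Pairing an old class $y$ with $n_0\chi'$ gives $y(\sigma)\in n_0^\perp$, so $y$ remains a Selmer class. Conversely, subtracting a multiple of $n_0\chi'$ from a new class makes it unramified at $v$, hence old. \qed
\\ \\
Proof of Theorem \ref{root}a): Start with the twist from Proposition \ref{SV}, and apply Proposition \ref{reduce} as long as possible. If $p=2$ and we arrive at $\dim S_N=\nu+1$, apply Proposition \ref{parity} and then Proposition \ref{reduce} once more. This gives (\ref{goal}). By (\ref{rank}), $A(K)$ is finite. By Lemma \ref{torsion}, $\gamma$ fixes all of $J'(K)$. Therefore $J'(K)/\pi^*J(K)$ embeds in $N^{G_K}=\F_pn_0$, and $x'$ maps to $n_0$. \qed

\subsection{The Selmer group $S_N$ in type III} \textbf{} \\ \\
\noindent
The function $X=f_1/f_0$ gives a map $q:C'\ra E'$ of odd degree $d$. Here $E'$ is the twist of $Y^2=cR(X)$ by $\chi$. The homomorphism $q_*$ factors through $A'$ and maps $N$ onto $E[2]$. We have
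\[ N=U_0\oplus U_1\oplus E[2]. \]
The summand $U_0$ consists of the vectors on $B_0$ with sum zero. The summand $U_1$ consists of the vectors on the other three blocks with sum zero on each block. The summand $E[2]$ consists of the vectors constant on blocks. These modules are simple and of different dimensions, hence mutually orthogonal. The induced map $S_N\ra\Sel_2(E')$ has kernel $S'\subset H^1(K,U_0\oplus U_1)$.

By Proposition \ref{SV} we may assume $S_V=0$. We adjust $\Sel_2(E')$ first, and then $S'$.

Let $t_E$ be an inertia element at $w_E$ acting on $E[2]$ as a transposition. By \cite[Lemma 3.5]{MR}, there is $\sigma$ agreeing with $t_E$ on $K(E[2])K^{\mathrm{ab}}$ at which some class of $\Sel_2(E')$ is nonzero, provided this group is nonzero. Steer $\sigma$ so that $\delta_\sigma$ is onto, and twist as in Lemma \ref{chars}b), with $w_E$ as the exceptional prime. Since $w_E\in\Sigma$, we still have $S_V=0$.

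This twist is ramified at one good prime $v$, with $\dim E'(K_v)[2]=1$. It is unramified at $w_E$ and trivial at the rest of $S$. For such a twist, \cite[Cor.~3.4(i)]{MR} says that $\dim\Sel_2(E')$ falls by one if some Selmer class is nonzero at $v$, and rises by one otherwise. So we can reach $\dim\Sel_2(E')=1$.

Suppose now that $\dim S'>\dim V^{G_K}$. By Lemma \ref{inflated}, some $y\in S'$ is nonzero on $G_{K_1}$. The module $y(G_{K_1})$ contains $U_0$ or $U_1$. It has no nonzero trivial quotient, so it equals $y([G_K,G_{K_1}])$.

Multiply the inertia element $t$ at $w$ by a commutator in $G_{K(V)}$ that permutes the $e_j$ cyclically. The product is odd on $B_0$ and even on $B\setminus B_0$. As $g\ge1$, we can steer it to an element $\sigma$ with $2g$ orbits on $B_0$ and three on $B\setminus B_0$. Then $N^\sigma=U_0^\sigma\oplus U_1^\sigma$, with summands of dimensions $2g-1$ and $2$.

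Further steering makes $\delta_\sigma$ any linear map $N^\sigma\ra V$ we like. Make it onto, with kernel spanned by a vector $n$ having both components nonzero. Finally, multiply $\sigma$ by an element of $[G_K,G_{K_1}]$ so that $(n,y(\sigma))\ne0$.

Twist as in Lemma \ref{chars}b), with $w$ as the exceptional prime. By Lemmas \ref{local} and \ref{nodal}, $S_V$ is unchanged. So is $\Sel_2(E')$, since $E'(K_v)[2]=0$ and $E'$ has good reduction at $w$. By Lemma \ref{drop}, $S_N$ is replaced by a subspace not containing $y$, so $S'$ shrinks. Eventually $\dim S'\le\dim V^{G_K}$.

Now (\ref{rank}) gives $\rank A(K)\le1$. By $(\ast_K)$ the curve $E'$ has rank one, and $q^*E'\subset A$. Hence $\rank J'(K)=\rank J(K)+1$. By Lemma \ref{torsion} and $N^{G_K}=0$, the torsion subgroup of $J'(K)$ is that of $\pi^*J(K)$. So $J'(K)\cong J(K)\oplus\Z$.

\subsection{Admissibility is inherited} \textbf{} \\ \\
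\noindent
The following result completes the proofs of Theorems \ref{root} and \ref{point}.

\begin{prop}
In all three types, $(C',x')$ and $C'$ are $p$-admissible. If $\ell\ne p$ and $C$ is $\ell$-admissible, so is $C'$.
\end{prop}
\pf For $\ell\ne p$ we have $J'[\ell]=J[\ell]\oplus A[\ell]$. Inertia at a prime $v\nmid\ell$ of $\Sigma_1$ acts on $A[\ell]$ through $\gamma$, which is central and has no nonzero fixed vector. So $H^1(K(A[\ell],\mu_\ell)/K,A[\ell])=0$. A nonzero class in $H^1(K,A[\ell])$ is therefore nonzero at some $\sigma$ fixing $A[\ell]$ and $\mu_\ell$. This proves the last assertion.

In types I and II we have $\kappa(x')(\gamma)\ne0$. Otherwise $x'$ would lie in $pJ'^\gamma\subset\pi^*J$. So it is enough to treat $(C',x')$, and we use the set $\Sigma\cup\Sigma_1$. Let $y\in H^1(K,J'[p])$ be Kummer at these places, with
\begin{equation}\label{unsep}
y(\sigma)\in\F_p\,\kappa(x')(\sigma)\quad\text{for all }\sigma\in G_F.
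\end{equation}
Then $y$ vanishes on $\ker\rho_\chi$, so we regard it as a cocycle on $\G$. Subtracting a multiple of $\kappa(x')$ and a coboundary, we may assume $y(\gamma)=0$. We must show that the class of $y$ is now zero.
\\ \\
\emph{Step 1: $y$ comes from $V$.} Since $\gamma$ is central, $y$ takes values in $J'[p]^\gamma=M$. At $v\in\Sigma_1$, it is the coboundary of a $p$-power torsion point $Q\in J'(\overline K_v)$. Inertia acts through $\gamma$, so $\gamma Q=Q$. Hence the image of $y$ in $H^1(\G,N)$ vanishes at the Frobenius of $v$, and so at every element of $\rho(G_F)$. By (P) and Shapiro's lemma, this image is zero. So we may assume that $y=\pi^*y_0$, where $y_0$ takes values in $V$ and $y_0(\gamma)=0$.
\\ \\
\emph{Step 2: $y_0$ vanishes on $\G^0$.} On $\G^0$ it is a homomorphism. As $\U$ is open in an affine space, $\G^0$ is generated by $\gamma$ and the local monodromies $t$ of collisions. Over $\C$, such a $t$ is supported over a small disc in $C$.

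Identify $J'[p]$ with $H_1(C',\F_p)$. Then $(t-1)J'[p]$ consists of classes of cycles supported over the disc. The same holds for $\kappa(x')(t)$, which is the class of $t\beta-\beta$ for a chain $\beta$ with boundary $x'$. By (\ref{unsep}), $\pi^*y_0(t)$ is also such a class. So its Poincar\'e dual vanishes over the complement of the disc. The cover is still ramified over this complement, so pullback to its preimage is injective on $H^1(C,\F_p)$. Therefore $y_0(t)=0$.
\\ \\
\emph{Step 3: $y_0\in\F_p\kappa(x)$.} This suffices, because $\pi^*x\in pJ'(K)$. By Step 2, $y_0$ is inflated from $\Gal(K_0/K)$. By Lemma \ref{norm} it is Kummer at $\Sigma$. Suppose $y_0\notin\F_p\kappa(x)$. Admissibility then gives $\sigma\in G_F$ and a $\sigma$-invariant linear form $\eta$ on $V$ with
\[ \eta(y_0(\sigma))\ne0,\qquad\eta(\kappa(x)(\sigma))=0. \]
We shall extend $\eta$ to $J'[p]$ at a degenerate point of the family.

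By Hilbert irreducibility, choose $K$-rational sections $s_i$ of $\LL_i$, for $i=0,1$, whose divisors $D_i$ have Galois group $\mathfrak S_d\times\mathfrak S_d$ over $K_0$. Alter $\sigma$, without changing it on $K_0$, so that it acts on each $D_i$ as a $d$-cycle. Let $\Omega\supset F$ be the fixed field of $\sigma$.

Regard $\eta$ as an \'etale $\Z/p\Z$-torsor on $C_\Omega$, normalized to have value zero on $z$. Its value on a divisor class $P$ of degree zero is $\eta\circ\kappa(P)\in H^1(\Omega,\F_p)$. So its value on each $D_i$ is zero. This value is the corestriction of $\eta|_{D_i}$. Corestriction is injective here, because $G_\Omega$ is procyclic and $p\nmid d$. Thus $\eta$ is trivial over $D_0$ and $D_1$.

Consider the following $\Omega$-point of the affine space containing $\U$. In type I, set every $hf_i$ equal to $s_i$. In type II, set $(f_0,f_1,f_2)=(s_0,s_1,(s_0s_1)^{p-1})$. In type III, set $(f_0,f_1,c)=(s_0,0,R(0))$. In each case $f=s^p$ for a section $s$ vanishing only on $D_0\cup D_1$.

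Extend this point to an $\Omega[[\varepsilon]]$-point whose generic point lies in $\U$. The curve $\mathcal Y:Y^p=f$ is finite and flat over $C_{\Omega[[\varepsilon]]}$. Up to universal homeomorphism, its special fibre consists of $p$ copies of $C_\Omega$ glued along the zeros of $s$. Put $\eta$ on one copy and the trivial torsor on the others, and glue them using the trivializations just found.

By proper base change, the resulting torsor lifts to $\mathcal Y$. Let $\eta'$ be its pullback to the normalized generic fibre, which is the member of our family over $\Omega((\varepsilon))$. It defines a Galois-invariant linear form on $J'[p]$. The ramification points specialize to zeros of $s$, where the torsor is trivial. Hence
\[ \eta'\circ\kappa(x')=0. \]
The trace along a finite flat map commutes with base change \cite[XVII, 6.2.3]{SGA4}. On the special fibre, the trace of our torsor is $\eta$. Hence
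\[ \eta'\circ\pi^*=\eta\quad\text{on }V. \]
The group $G_{\Omega((\varepsilon))}$ maps onto $G_\Omega$. Its image in $\G$ lies in $\rho_\chi(G_F)$. So some element of $\rho_\chi(G_F)$ fixes $\eta'$, and at that element $\eta'\circ y\ne0$ while $\eta'\circ\kappa(x')=0$. This contradicts (\ref{unsep}). \qed

\end{document}
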